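# Local CR embedding in dimension five and higher, with sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every strictly pseudoconvex CR manifold of dimension $2n-1\ge5$ embeds locally in $\mathbb C^n$. This settles the five-dimensional case of the local embedding problem. If the structure is of Hölder–Zygmund class $\Lambda^m$, $3/2<m\le\infty$, the embedding is of class $\Lambda^{m+1/2}$. The gain of $1/2$ is optimal, and $m>3/2$ is exactly the range in which a $C^2$ embedding always exists.

## 1. Introduction

A CR structure near $0\in\mathbb R^{2n-1}$ is the span of complex vector fields $L_1,\dots,L_{n-1}$ such that the $L_\alpha,\bar L_\alpha$ are pointwise independent and each $[L_\alpha,L_\beta]$ lies in the span of the $L_\gamma$. It is strictly pseudoconvex if its Levi form is definite. A *local CR embedding* is an embedding $Z$ of a neighborhood of $0$ into $\mathbb C^n$ with $L_\alpha Z=0$ for all $\alpha$.

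The Hölder–Zygmund class $\Lambda^s$ equals $C^s$ for noninteger $s>0$ and contains $C^s$ for integer $s>0$. We put $\Lambda^\infty=C^\infty$.

**Previous results.** For smooth strictly pseudoconvex structures, local embeddings were constructed by Kuranishi [K] in dimension $\ge9$ and by Akahori [A] in dimension $\ge7$. Webster [W] and Catlin [C] gave other proofs. Nirenberg [N] found counterexamples in dimension 3.

In dimension 5, compact manifolds embed by Boutet de Monvel [B]. To my knowledge the local problem has remained open; see [BHN, GW1]. Nagel and Rosay [NR] showed that the local homotopy formula used in Webster's proof does not exist in that dimension.

In finite smoothness, after [W] and Ma–Michel [MM], the best result I know is due to Gong and Webster [GW1]. In dimension $\ge7$, a $C^m$ structure has an embedding of class $C^a$ for all $a<m+1/2$ if $m\ge4$ is an integer, and for all $a<m$ if $m>3$ is real. They conjectured that $m\ge2$ suffices and suggested that $a=m+1/2$ might be attained.

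**Theorem 1.** *Let $2n-1\ge5$ and $3/2<m\le\infty$. Every strictly pseudoconvex CR structure of class $\Lambda^m$ near $0\in\mathbb R^{2n-1}$ has a local CR embedding of class $\Lambda^{m+1/2}$ onto a strictly convex hypersurface in $\mathbb C^n$.*

**Theorem 2.** *Let $n\ge2$ and $1<m<\infty$. There is a strictly pseudoconvex CR structure of class $C^m$ near $0\in\mathbb R^{2n-1}$ with no local CR embedding of class $C^a$ for any $a>m+1/2$. If $m\le3/2$, it has no local CR embedding of class $C^2$.*

**What is new.**

- Theorem 1 includes dimension five, where it is new even for $C^\infty$ structures.
- In every dimension $\ge5$ it attains the endpoint $m+1/2$, for all real $m>3/2$. This answers both regularity questions of [GW1], and Theorem 2 shows that the exponent is sharp.
- Combined with the Andreotti–Hill theorem for embedded hypersurfaces (see [BHN, Theorem 1]), it gives the Poincaré lemma for smooth $(0,1)$-forms on smooth abstract strictly pseudoconvex CR 5-manifolds. This is the other open problem stated in [BHN].

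I do not address the existence of embeddings rougher than $C^2$ when $m\le3/2$.

**Method.** We use only Henkin's homotopy formula on *compact* strictly convex hypersurfaces, which holds in dimension five. Given an approximate embedding, we cut off its error. We then multiply by $e^{\tau h}$, where $h$ is nearly CR and $\operatorname{Re}h$ is positive inside the domain and nearly zero where the cutoff varies.

The cutoff term is not quadratically small, but it hardly changes when $\tau$ increases. Each step therefore lets us increase $\tau$ while almost preserving the weighted bound. A slight shrinking of the domain turns the larger weight into a smaller error. A separate linear operator restores the lost derivatives.

Iteration with Henkin's operators is due to Webster [W]. The initial dilation and the use of the Friedrichs commutator follow [GW1]. The weights are in the spirit of Carleman estimates. Section 4 uses standard Littlewood–Paley and paraproduct techniques [BCD].

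## 2. Preliminaries

### 2.1. Norms and commutators

Put $d=2n-1$, and let $B_R\subset\mathbb R^d$ be the ball of radius $R$ about $0$. Let $I=\sum\Delta_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood–Paley decomposition. For $\lambda\ge2$, the spectrum (Fourier support) of $\Delta_\lambda u$ lies in $\lambda/2\le|\xi|\le2\lambda$.

Write $\|u\|_0$ for the sup norm, and for $s>0$ let $\|u\|_s=\sup_\lambda\lambda^s\|\Delta_\lambda u\|_0$ be the norm of $\Lambda^s(\mathbb R^d)$. For open $U$, let $\|u\|_{s,U}$ be the infimum of the norms of extensions of $u|_U$. We use the product estimate $\|uv\|_s\le C_s\|u\|_s\|v\|_s$ and the following fact [BCD, Ch. 2].

**(F)** If $s>0$, each $u_\lambda$ has spectrum in $|\xi|\le8\lambda$, and $\|u_\lambda\|_0\le b\lambda^{-s}$, then $\|\sum u_\lambda\|_s\le C_sb$.

Let $S_\delta$ be convolution with a standard nonnegative mollifier supported in $B_\delta$.

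**Lemma 3.** *Let $X=c\cdot\nabla$ with $c\in C^1_c(\mathbb R^d)$.*

*(a) If $T$ is convolution with $K_\delta=\delta^{-d}K(\cdot/\delta)$, where $K$ is a Schwartz function, then $\|[T,X]u\|_0\le C\delta^s\|\nabla c\|_0\|u\|_s$ for $0\le s<1$.*

*(b) If $k>1$, $0\le s\le k$ and $\lambda\ge16$, then $\|[\Delta_\lambda,X]u\|_0\le C\lambda^{-s}\|c\|_k\|u\|_s$.*

*Proof.* Part (a) follows from
$$[T,X]u(x)=-\int\operatorname{div}_y\big(K_\delta(x-y)(c(y)-c(x))\big)\,(u(y)-u(x))\,dy.$$

In (b) we may assume $s>0$. Let $u'=\sum_{\mu\le\lambda/16}\Delta_\mu u$, and define $c'$ likewise. Since $\|u-u'\|_0\le C\lambda^{-s}\|u\|_s$, part (a) handles $u-u'$. Considering spectra gives $[\Delta_\lambda,X]u'=\Delta_\lambda((c-c')\cdot\nabla u')$. This is bounded by
$$C\|c\|_k\|u\|_s\,\lambda^{-k}\sum_{\mu\le\lambda}\mu^{1-s}\le C\|c\|_k\|u\|_s\,\lambda^{-s}.\qquad\square$$

### 2.2. Normalization

In Sections 2–5 we assume the hypotheses of Theorem 1 and fix $m_0\in(3/2,2)$ with $m_0\le m$. Use coordinates $x=(z,t)\in\mathbb C^{n-1}\times\mathbb R$. After a linear change of coordinates and a change of frame,
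$$L_\alpha=\partial_{\bar z_\alpha}+\sum_\beta A_{\alpha\beta}\partial_{z_\beta}+E_\alpha\partial_t,\tag{1}$$
with $A(0)=0$ and $E(0)=0$. For a frame of the form (1), integrability means $[L_\alpha,L_\beta]=0$.

In particular, $\partial_{\bar z_\beta}E_\alpha(0)$ is symmetric. Replacing $t$ by $t-q(z)$, for a suitable real quadratic form $q$, removes this matrix and the Hermitian part of $\partial_{z_\beta}E_\alpha(0)$. The remaining skew-Hermitian part is a nonzero multiple of the Levi matrix. After a complex linear change of $z$, and possibly $t\mapsto-t$, we have
$$E_\alpha=-iz_\alpha+\tilde E_\alpha,\qquad \tilde E(0)=0,\qquad\nabla_{z,\bar z}\tilde E(0)=0.$$

Let $L^0_\alpha=\partial_{\bar z_\alpha}-iz_\alpha\partial_t$. Nonisotropic dilation replaces the coefficients of $L_\alpha-L_\alpha^0$ by $A(\sigma z,\sigma^2t)$ and $\sigma^{-1}\tilde E(\sigma z,\sigma^2t)$. These are $O(\sigma^{m_0-1})$ in $C^{m_0}(B_5)$ as $\sigma\to0$.

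Fix $\kappa\in C_c^\infty(B_5)$ with $\kappa=1$ on $B_4$. We may thus assume that the structure is defined on $B_5$ and that
$$\eta:=\sum_\alpha\|\kappa(L_\alpha-L^0_\alpha)\|_{m_0}$$
is as small as we wish.

By a *1-form* we mean an expression $g=\sum g_\alpha d\bar z_\alpha$. Define
$$Du=\kappa\sum_\alpha(L_\alpha u)\,d\bar z_\alpha,\qquad Dg=\sum_\alpha Dg_\alpha\wedge d\bar z_\alpha .$$
The operator $D$ obeys the Leibniz rule, and $D^2u=0$ on $B_4$ for $u\in C^2$. Operators act componentwise on $\mathbb C^n$-valued functions and forms.

### 2.3. Approximate embeddings

Put $w=t+i|z|^2$ and
$$Z^0=\Big(\frac{2z}{i+w},\ \frac{i-w}{i+w}\Big).$$
This is a diffeomorphism of $\mathbb R^d$ onto the unit sphere minus a point, and $L_\alpha^0Z^0=0$. Hence $\|DZ^0\|_{m_0}\le C\eta$. The real part of its last component is $\varphi^0=(1-|w|^2)/|i+w|^2$, so
$$\varphi^0\le\varphi^0(0)=1,\qquad\{\varphi^0\ge0\}\Subset B_2.\tag{2}$$

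Call a smooth map $W:\mathbb R^d\to\mathbb C^n$ *admissible* if $W-Z^0$ is supported in $B_5$ and $\|W-Z^0\|_{C^2}\le\eta_0$. Here $\eta_0>0$ is a small constant depending only on $n$.

For such $W$, the matrix $J=\partial W/\partial(z,t)$ has a uniformly bounded inverse on $B_5$. So there are unique fields $L^W_\alpha$ of the form (1) with $L_\alpha^WW=0$. They commute, and their coefficients are uniformly bounded in $C^1(B_5)$.

Define $D_W$ like $D$, using $L_\alpha^W$. Since $L_\alpha-L^W_\alpha=(J^{-1}L_\alpha W)\cdot(\partial_z,\partial_t)$, we have pointwise, for functions and forms,
$$|(D-D_W)g|\le C\,|DW|\,|\nabla g|.\tag{3}$$

## 3. The compact homotopy formula

We use the following theorem of Henkin [H]; see also [CS, §11.3].

Let $\Sigma=\{r=0\}\subset\mathbb C^n$, $n\ge3$, bound a bounded domain with smooth strictly convex defining function $r$. Write $r_\zeta=(\partial r/\partial\zeta_l)_l$, and put
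$$\Phi=r_\zeta\cdot(\zeta-\xi),\qquad\Psi=r_\xi\cdot(\zeta-\xi).$$
Then every smooth $(0,1)$-form $g$ on $\Sigma$ satisfies
$$g=\bar\partial_bR_1g+R_2\bar\partial_bg.\tag{4}$$
Here, for a $(0,q)$-form $g$, the form $R_qg(\xi)$ is the tangential part of
$$c_{n,q}\int_\Sigma g(\zeta)\wedge\frac{(r_\zeta\cdot d\zeta)\wedge(r_\xi\cdot d\zeta)\wedge(\bar\partial\partial r(\zeta))^{n-1-q}\wedge(\bar\partial_\xi(r_\xi\cdot d\zeta))^{q-1}}{\Phi^{n-q}\,\Psi^q}.$$

Formula (4) is the only place where $n\ge3$ is needed. The estimates below are classical (compare [H, GW2]). We include the proof because uniformity matters.

**Lemma 4.** *For admissible $W$ there is a linear operator $P_W$, taking 1-forms $g\in C^1_c(B_4)$ to functions supported in $B_5$, such that*
$$\|P_Wg\|_{1/2}\le C\|g\|_0,\qquad\|g-D_WP_Wg\|_0\le C\|D_Wg\|_0.$$
*If also $\|W-Z^0\|_{C^3}\le1$, then $\|g-D_WP_Wg\|_{1/2}\le C\|D_Wg\|_0$. Derivatives are distributional, and $C$ depends only on $n$.*

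*Proof.* The map $W\circ(Z^0)^{-1}$ extends to a map of the sphere that is $C^2$-close to the inclusion. Its image $\Sigma$ is a radial graph. It therefore has a smooth defining function $r$ that is $C^2$-close to $|\zeta|^2-1$. Under the extra hypothesis, $r$ is also bounded in $C^3$ near $\Sigma$.

Identify forms on $\Sigma$ with their coefficients in the commuting frame $L^W_\alpha$. Then $D_W=\kappa\bar\partial_b$. Fix $\tilde\kappa\in C_c^\infty(B_5)$ equal to $1$ near $\operatorname{supp}\kappa$, and put $P_Wg=\tilde\kappa R_1g$. For smooth $g$, formula (4) gives
$$g-D_WP_Wg=\kappa R_2D_Wg.$$

The coefficients of $R_qg$ are finite sums of terms
$$a(\xi)\int_\Sigma K(\zeta,\xi)\gamma(\zeta)\,dS(\zeta),\qquad K=\frac{r_{\zeta_l}-r_{\xi_l}}{\Phi^{n-q}\Psi^q},\qquad\|\gamma\|_0\le C\|g\|_0.$$
For $q=1$ we have $a=1$. For $q=2$ the factor $a$ involves at most second derivatives of $r$ and first derivatives of $W$. It is bounded on $W(B_5)$, and uniformly Lipschitz there under the extra hypothesis. It thus suffices to show that $K$ maps $L^\infty$ to $C^{1/2}$ uniformly.

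On $\Sigma\times\Sigma$, convexity gives $|\Phi|,|\Psi|\ge c|\zeta-\xi|^2$. Also $|\Phi-\Psi|\le C|\zeta-\xi|^2$. Hence $|\Phi|$ and $|\Psi|$ are comparable. Using only the $C^2$ bound for $r$, we obtain
$$|K|\le C|\Psi|^{1/2-n},\qquad|\nabla_\xi K|\le C|\Psi|^{-1/2-n}.$$

Near $\xi$, the surface is a graph over its tangent plane, on which $\operatorname{Im}\Psi$ is one linear coordinate. On $\{|\Psi|\le h\}$ the other $2n-2$ coordinates are $O(h^{1/2})$. So this set has area at most $Ch^n$. Dyadic summation gives
$$\int_{|\Psi|\le h}|K|\,dS\le Ch^{1/2},\qquad\int_{|\Psi|\ge h}|\Psi|^{-1/2-n}dS\le Ch^{-1/2}.$$
The first bound gives the sup estimate.

For $|\xi-\xi'|=h$, split the integral at $|\Psi(\zeta,\xi)|=C'h$ with $C'$ large, noting that $\Psi$ is Lipschitz in $\xi$. On the inner part, apply the first bound at $\xi$ and at $\xi'$. On the outer part, integrate $\nabla_\xi K$ along a path in $\Sigma$ of length $O(h)$ and apply the second bound. Both parts contribute $O(h^{1/2})\|\gamma\|_0$.

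Approximation in $C^1$ extends the estimates to all $g\in C_c^1(B_4)$. $\square$

## 4. A regularizing operator

From now on $\eta\le\eta_1$, where $\eta_1(n,m_0)>0$ is small enough for the next lemma.

**Lemma 5.** *For each $p\in B_{7/2}$ there is an admissible $W_p$ with $\|W_p-Z^0\|_{C^3}\le1$ and $|DW_p(x)|\le C|x-p|^{3/2}$.*

*Proof.* Put $e_\alpha=\bar z_\alpha-\bar z_\alpha(p)$ and
$$y_\beta=z_\beta-z_\beta(p)-\sum_\alpha A_{\alpha\beta}(p)e_\alpha,\qquad y_n=t-t(p)-\sum_\alpha E_\alpha(p)e_\alpha .$$
These functions form a basis of the complex-valued affine functions vanishing at $p$. They satisfy $L_\alpha e_\beta=\delta_{\alpha\beta}$ and $L_\alpha y_l(p)=0$.

Write the first-order Taylor polynomial of $L_\alpha Z^0$ at $p$ as
$$c_\alpha+\sum_\beta c_{\alpha\beta}e_\beta+\sum_lc'_{\alpha l}y_l.$$
All coefficients are $O(\eta)$. The matrix $c_{\alpha\beta}=L_\beta L_\alpha Z^0(p)$ is symmetric. Set
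$$W_p=Z^0-\kappa\Big(\sum c_\alpha e_\alpha+\tfrac12\sum c_{\alpha\beta}e_\alpha e_\beta+\sum c'_{\alpha l}e_\alpha y_l\Big).$$
Then $\|W_p-Z^0\|_{C^3}\le C\eta$. The form $DW_p$ is bounded in $C^{3/2}$, and it vanishes at $p$ together with its first derivatives. $\square$

**Proposition 6.** *There is a linear operator $G$, from 1-forms $g\in C^1_c(B_2)$ to functions on $\mathbb R^d$, with the following property. Let $k\in[m_0,m]$ be finite, $0\le s\le k$, and $s^+=\min(s+\frac1{10},k)$. Then*
$$\|Gg\|_{s+1/2}\le C\|g\|_s,\qquad\|g-DGg\|_{s^+}\le C(\|g\|_s+\|Dg\|_s).$$
*The operator does not depend on $s$ or $k$. The constant depends only on $n,m_0,s,k$ and a bound for the $\Lambda^k$ norm of the coefficients of $D$.*

*Proof.* **Step 1: one frequency.** Put $F=\Delta_\lambda g$ and $b=\lambda^{-s}(\|g\|_s+\|Dg\|_s)$. We construct $u_\lambda$, linear in $g$ and with spectrum in $|\xi|\le4\lambda$, such that
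$$\|u_\lambda\|_0\le C\lambda^{-1/2}\|F\|_0,\qquad\|F-Du_\lambda\|_0\le C\lambda^{-1/10}b.\tag{5}$$

For $\lambda<2^8$ take $u_\lambda=0$. Otherwise put $\rho=\lambda^{-2/5}<1/8$. By Bernstein's inequality and Lemma 3(b),
$$\|F\|_0+\lambda^{-1}\|\nabla F\|_0+\|DF\|_0\le Cb.$$
Outside $B_3$ we have $|F|\le C\lambda^{-1}b$, because $g$ is supported in $B_2$ and the kernel of $\Delta_\lambda$ decays rapidly.

Choose points $p\in B_{7/2}$ and functions $0\le\chi_p\in C_c^\infty(B(p,\rho))$ with bounded overlap, such that $\sum\chi_p\le1$ with equality on $B_3$. Choose cutoffs $\tilde\chi_p\in C_c^\infty(B(p,3\rho))$ equal to $1$ on $B(p,2\rho)$. We take all these functions to have gradient $O(\rho^{-1})$.

Let $T$ be the Fourier multiplier with symbol $\vartheta(\xi/\lambda)$. Here $\vartheta$ is smooth, supported in $1/4\le|\xi|\le4$, and equal to $1$ on $1/2\le|\xi|\le2$. Then $TF=F$, and for every $v$,
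$$\|Tv\|_0+\lambda^{-1}\|\nabla Tv\|_0\le C\lambda^{-1/2}\|v\|_{1/2}.\tag{6}$$

Put $D_p=D_{W_p}$, $F_p=\tilde\chi_pF$ and $v_p=P_{W_p}F_p$. By (3) and Lemma 5,
$$\|D_pF_p\|_0\le C(1+\rho^{-1}+\rho^{3/2}\lambda)b\le C\lambda^{2/5}b.$$
Lemma 4 gives
$$\|v_p\|_{1/2}\le C\|F\|_0,\qquad\|F_p-D_pv_p\|_{1/2}\le C\lambda^{2/5}b.$$
Now write
$$F-DTv_p=T(F-F_p)+T(F_p-D_pv_p)+[T,D_p]v_p+(D_p-D)Tv_p.$$
On $B(p,\rho)$ the four terms are bounded, in order, by $Cb$ times:

- $(\lambda\rho)^{-1}=\lambda^{-3/5}$, since $F=F_p$ on $B(p,2\rho)$;
- $\lambda^{-1/2+2/5}=\lambda^{-1/10}$, by (6);
- $\lambda^{-1/2}$, by Lemma 3(a);
- $\rho^{3/2}\lambda^{1/2}=\lambda^{-1/10}$, by (3), (6) and Lemma 5.

Let $u=\sum\chi_pTv_p$. Then $\|u\|_0\le C\lambda^{-1/2}\|F\|_0$. Since $\rho^{-1}\lambda^{-1/2}=\lambda^{-1/10}$,
$$F-Du=\Big(1-\sum\chi_p\Big)F+\sum\chi_p(F-DTv_p)-\sum(Tv_p)D\chi_p=O(\lambda^{-1/10}b).$$
Set $u_\lambda=Tu$. Then $F-Du_\lambda=T(F-Du)+[T,D]u$, and Lemma 3(a) gives (5).

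**Step 2: summation.** Put $Gg=\sum u_\lambda$. The first estimate of the proposition follows from (5) and (F).

Write $Du=c\cdot\nabla u$, and let $D^\lambda$ be the operator with coefficients $\sum_{\mu\le\lambda}\Delta_\mu c$. Then
$$g-DGg=\sum_\lambda(\Delta_\lambda g-D^\lambda u_\lambda)-\sum_\mu\Delta_\mu c\cdot\sum_{\lambda<\mu}\nabla u_\lambda.$$
All these series converge absolutely because $g\in C^1$.

We have $\|(D-D^\lambda)u_\lambda\|_0\le C\lambda^{-1/2}b$. So by (5) and (F), the first series is bounded in $\Lambda^{s+1/10}$ by $C(\|g\|_s+\|Dg\|_s)$.

The $\mu$-th term of the second series has spectrum in $|\xi|\le8\mu$. Its sup norm is at most
$$C\mu^{-k}\sum_{\lambda<\mu}\lambda^{1/2-s}\|g\|_s.$$
This is at most $C\mu^{-k}\|g\|_s$ if $s>1/2$, and at most $C\mu^{-1}\|g\|_s$ if $s\le1/2$. In both cases it is at most $C\mu^{-s^+}\|g\|_s$, and (F) applies. $\square$

## 5. Proof of Theorem 1

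### 5.1. The inductive statement

Let $j_0$ be a large integer. For $j\ge j_0$ put
$$\varepsilon_j=\exp(-j^{5/4}),\qquad a_{j_0}=\tfrac14,\qquad a_{j+1}=a_j+j^{-3/2}.$$
For large $j_0$, every $a_j$ is less than $1/2$.

We construct maps $Z_j=Z^0+Y_j$, with $Y_j$ supported in $B_2$ and $Y_{j_0}=0$. Writing $Y_j^n$ for the last component, define
$$\varphi_j=\varphi^0+\operatorname{Re}S_{j^{-2}}Y_j^n,\qquad\psi_j=j^2(\varphi_j-a_j),\qquad U_j=\{\psi_j>0\},$$
$$N_j(s)=\|e^{\psi_j}DZ_j\|_{s,U_j}.$$
The inductive statement is
$$\|Y_j\|_{m_0+1/2}\le\sum_{j_0\le l<j}e^{-l},\qquad N_j(m_0)\le\varepsilon_j.\tag{$H_j$}$$

Since $m_0+1/2>2$, this implies $\|Y_j\|_{C^2}\le Ce^{-j_0}\le\min(\eta_0,1/8)$. By (2), it follows that
$$\varphi_j-a_j<1,\qquad U:=\{\varphi^0>3/4\}\subset U_j\Subset B_2,\qquad\|\varphi_j\|_{C^l(B_6)}\le C_lj^{2l}.\tag{7}$$

**Constants.** Below, $k\in[m_0,m]$ is finite and $0\le s\le k$. The symbol $\mathcal P$ denotes a factor $Cj^C$, and $\mathcal E$ denotes a factor $Ce^{Cj}$. The constant $C$ is independent of $j$ and $j_0$. It may depend on $n$, $m_0$, the orders of the norms involved, and a bound for the $\Lambda^k$ norm of the coefficients of $D$.

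The proof that $(H_j)$ implies $(H_{j+1})$ uses only $k=m_0$ and finitely many norms. Its constants are therefore uniform for $\eta\le\eta_1$. We first choose $j_0$ large enough for this implication. We then dilate to make $\eta$ so small that $N_{j_0}(m_0)\le C(j_0)\eta\le\varepsilon_{j_0}$. This gives $(H_{j_0})$.

Now assume $(H_j)$, and put
$$f=DZ_j,\qquad\tau=(j+1)^2,\qquad\psi=\tau(\varphi_j-a_j).$$
Fix a smooth function $\chi$ on $\mathbb R$ that is $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. For $0\le\nu\le21$ define
$$V_\nu=\{\psi>\nu\},\qquad\chi_\nu=\chi(\psi-\nu),\qquad|g|_{s,\nu}=\|e^\psi g\|_{s,V_\nu}.$$
Thus $V_0=U_j$, $\chi_\nu\in C_c^\infty(V_\nu)$, and $\chi_\nu=1$ on $V_{\nu+1}$. Each fixed $C^l$ norm of $\chi_\nu$ and of $\chi_\nu e^{-\psi}$ is at most $\mathcal P$.

By (7), $\psi-\psi_j=(2j+1)(\varphi_j-a_j)\le3j$. Hence $|f|_{s,0}\le\mathcal EN_j(s)$, and on $V_0$,
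$$|f|\le C\varepsilon_j,\qquad e^\psi(|f|+|\nabla f|)\le\mathcal Pe^{3j}\varepsilon_j.\tag{8}$$

### 5.2. Increasing the weight

The first correction removes the factor $e^{3j}$ from the weighted sup norm. Put
$$\delta=e^{-6j},\qquad W=Z^0+S_\delta Y_j,\qquad H=\tau(W^n-a_j),$$
where $W^n$ is the last component of $W$. Then $W$ is admissible and $D_WH=0$. We have $|\nabla H|\le C\tau$ on $B_6$, and
$$|\operatorname{Re}H-\psi|\le C\tau(\delta+j^{-2})\|Y_j\|_{C^1}\le1.$$

Also $\|W-Z_j\|_{C^1}\le C\delta$ and $\varepsilon_j\le\delta$. So $|DW|\le C\delta$ on $V_0$, and by (3),
$$|(D-D_W)u|\le C\delta|\nabla u|\quad\text{on }V_0\tag{9}$$
for any $C^1$ function or form $u$.

Let $g=\chi_0e^Hf$. By (8), $\|g\|_{C^1}\le\mathcal Pe^{3j}\varepsilon_j$. Since $Df=0$ on $B_4$ and $D_WH=0$,
$$D_Wg=e^HD\chi_0\wedge f+e^H(D_W-D)(\chi_0f).$$
On the support of $D\chi_0$ we have $\psi\le1$, so $|e^H|\le e^2$ there. The first term is therefore at most $\mathcal P\varepsilon_j$, with no factor $e^{3j}$. By (8) and (9), the second term is at most $\mathcal P\delta e^{3j}\varepsilon_j$. Thus $\|D_Wg\|_0\le\mathcal P\varepsilon_j$.

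By Lemma 4, the function $v=P_Wg$ satisfies
$$\|v\|_{1/2}\le\mathcal Pe^{3j}\varepsilon_j,\qquad\|g-D_Wv\|_0\le\mathcal P\varepsilon_j.$$
Define
$$u_0=e^{-H}S_\delta v,\qquad Z^{(1)}=Z_j-\chi_0u_0,\qquad f^{(1)}=DZ^{(1)}.$$
On $V_1$, where $\chi_0=1$,
$$e^Hf^{(1)}=(g-S_\delta g)+S_\delta(g-D_Wv)+[S_\delta,D_W]v+e^H(D_W-D)u_0.$$
Using Lemma 3(a) for the third term and (9) for the fourth, the four terms are at most
$$C\delta\|g\|_{C^1},\qquad\mathcal P\varepsilon_j,\qquad C\delta^{1/2}\|v\|_{1/2},\qquad C\delta(\tau+\delta^{-1/2})\|v\|_{1/2}.$$
Since $\delta^{1/2}e^{3j}=1$, we conclude that
$$|f^{(1)}|_{0,1}\le\mathcal P\varepsilon_j.\tag{10}$$

For higher norms a crude bound suffices. Each fixed $C^l$ norm of $e^\psi u_0=e^{\psi-H}S_\delta v$ is at most $\mathcal E\varepsilon_j$. Indeed, $|e^{\psi-H}|\le e$, and each derivative costs at most a fixed power of $\delta^{-1}$. Therefore
$$\|\chi_0u_0\|_{s+1/2}+|f^{(1)}|_{s,1}\le\mathcal E\,(N_j(s)+\varepsilon_j).\tag{11}$$

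### 5.3. Recovering two derivatives

For $\nu=1,\dots,20$ define successively
$$g_\nu=\chi_\nu e^\psi f^{(\nu)},\qquad Z^{(\nu+1)}=Z^{(\nu)}-\chi_\nu e^{-\psi}Gg_\nu,\qquad f^{(\nu+1)}=DZ^{(\nu+1)}.$$
Inductively, by (11) and by (12) below with $s=k=m_0$, each $Z^{(\nu)}$ is $C^2$. So $g_\nu\in C_c^1(B_2)$ and $Df^{(\nu)}=0$ on $B_4$. It follows that
$$Dg_\nu=(D\chi_\nu+\chi_\nu D\psi)\wedge e^\psi f^{(\nu)},\qquad\|g_\nu\|_s+\|Dg_\nu\|_s\le\mathcal P|f^{(\nu)}|_{s,\nu}.$$
On $V_{\nu+1}$ we have
$$e^\psi f^{(\nu+1)}=g_\nu-DGg_\nu+(Gg_\nu)D\psi .$$
Since $\|D\psi\|_k\le\mathcal P$, Proposition 6 gives
$$\|Z^{(\nu+1)}-Z^{(\nu)}\|_{s+1/2}+|f^{(\nu+1)}|_{s^+,\nu+1}\le\mathcal P|f^{(\nu)}|_{s,\nu}.\tag{12}$$

Set $Z_{j+1}=Z^{(21)}$. Apply (12) twenty times with $k=m_0<2$, starting from (10). This gives
$$|DZ_{j+1}|_{m_0,21}\le\mathcal P\varepsilon_j.\tag{13}$$
Starting instead from (11), for any $k$ and $s$, gives
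$$\|Z_{j+1}-Z_j\|_{s+1/2}+|DZ_{j+1}|_{\min(s+2,k),21}\le\mathcal E\,(N_j(s)+\varepsilon_j).\tag{14}$$

### 5.4. Closing the induction

Take $s=k=m_0$ in (14). For large $j_0$,
$$\|Z_{j+1}-Z_j\|_{m_0+1/2}\le Ce^{Cj-j^{5/4}}\le e^{-j}.$$
This proves the first half of $(H_{j+1})$.

Put $\omega=\tau(\varphi_{j+1}-\varphi_j)$. Then
$$|\omega|\le C\tau(j^{-2}e^{-j_0}+e^{-j})\le1,$$
and each fixed $C^l$ norm of $\omega$ is at most $\mathcal P$. By definition,
$$\psi_{j+1}=\psi+\omega-\tau j^{-3/2},\qquad\tau j^{-3/2}\ge\sqrt j.$$
Hence $U_{j+1}\subset\{\psi>\sqrt j-1\}\subset V_{21}$, and
$$N_{j+1}(s)\le\mathcal Pe^{-\sqrt j}\,|DZ_{j+1}|_{s,21}.\tag{15}$$

We have $\varepsilon_j/\varepsilon_{j+1}\le\exp(2j^{1/4})$. So (13) and (15) give, for large $j_0$,
$$N_{j+1}(m_0)\le Cj^C\exp(-j^{1/2}+2j^{1/4})\,\varepsilon_{j+1}\le\varepsilon_{j+1}.$$
This proves $(H_{j+1})$.

### 5.5. Convergence

The sequence $Z_j$ is now fixed, and it does not depend on $k$. Let $k\in[m_0,m]$ be finite.

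Suppose that for some $s\in[m_0,k]$ we have $N_j(s)\le Ce^{Cj}\varepsilon_j$ for all $j\ge j_0$. By (14) and (15), a bound of the same form holds for $N_j(\min(s+2,k))$ when $j>j_0$. It also holds for $j=j_0$ after increasing $C$, because $DZ^0\in\Lambda^k$.

Starting from $s=m_0$, we reach $s=k$ in finitely many steps. Then (14) gives
$$\sum_j\|Z_{j+1}-Z_j\|_{k+1/2}\le\sum_jC_k\,e^{C_kj-j^{5/4}}<\infty.$$
Take $k=m$ if $m$ is finite, and every finite $k$ otherwise. The limit $Z=\lim Z_j$ is of class $\Lambda^{m+1/2}$.

By (7) and (8), $|DZ_j|\le C\varepsilon_j$ on the neighborhood $U$ of $0$. Hence $L_\alpha Z=0$ on $U$. Finally, $\|Z-Z^0\|_{C^2}\le\eta_0$, so $Z$ embeds $U$ onto an open subset of a strictly convex $C^2$ perturbation of the sphere. This proves Theorem 1. $\square$

## 6. Proof of Theorem 2

**The structure.** Let $X=\partial_{z_1}-i\bar z_1\partial_t$. It annihilates $z_2,\dots,z_{n-1}$ and $w$. Fix $\phi\in C_c^\infty(B_1)$ with $L_1^0\phi\not\equiv0$. Put
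$$r_j=4^{-j},\qquad\Theta_j(z,t)=\big(z/r_j,\ (t-2^{-j})/r_j^2\big).$$
Let $\gamma_j=1$ if $m\notin\mathbb Z$, and $\gamma_j=1/j$ if $m\in\mathbb Z$. Summing over large $j$, define
$$h=\sum_j\gamma_jr_j^{2m+1}\,\phi\circ\Theta_j,\qquad\mu_\alpha=\frac{L^0_\alpha h}{1+Xh},\qquad L_\alpha=L_\alpha^0-\mu_\alpha X.$$

The summands have disjoint supports. By the homogeneity of $L^0_\alpha$ and $X$,
$$\mu_\alpha=\sum_j\gamma_jr_j^{2m}\Big(\frac{L^0_\alpha\phi}{1+\gamma_jr_j^{2m}X\phi}\Big)\circ\Theta_j.$$
The $j$-th term has $C^m$ norm $O(\gamma_j)$, and its $C^{\lfloor m\rfloor}$ norm tends to $0$. Since the supports are disjoint, $\mu_\alpha\in C^m$, and $\mu_\alpha$ vanishes at $0$ together with its first derivatives.

The $L_\alpha$ have the form (1) and annihilate $z_1+h,z_2,\dots,z_{n-1},w$. These functions are smooth away from $0$, and their Jacobian with respect to $(z,t)$ is invertible. So $[L_\alpha,L_\beta]=0$ away from $0$, and at $0$ by continuity. The Levi form at $0$ is that of the $L^0_\alpha$. We have thus defined a strictly pseudoconvex CR structure of class $C^m$ near $0$.

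**The obstruction.** Let $Z$ be a $C^1$ local CR embedding. Since $Z$ is an immersion and $\partial_{\bar z_1}Z(0)=0$, some component $u$ has $Xu(0)\ne0$. Put $u_j=u\circ\Theta_j^{-1}$. The equation $L_1^0u=\mu_1Xu$ gives, uniformly on $B_1$,
$$L_1^0u_j=\gamma_jr_j^{2m+1}\big(Xu(0)\,L_1^0\phi+o(1)\big).$$

Take a large integer $N$, and let $\theta=\partial_t^{2N}\overline{L_1^0\phi}$. Then $\int\theta\,L_1^0\phi=(-1)^N\int|\partial_t^NL_1^0\phi|^2\ne0$. Hence, for some $c>0$ and all large $j$,
$$\Big|\int u_j\,L_1^0\theta\Big|=\Big|\int\theta\,L_1^0u_j\Big|\ge c\,\gamma_jr_j^{2m+1}.\tag{16}$$

For each fixed $z$, the function $L_1^0\theta$ is orthogonal to polynomials in $t$ of degree less than $2N$. In the left side of (16) we may therefore subtract from $u_j(z,t)=u(r_jz,2^{-j}+r_j^2t)$ its Taylor polynomial in $t$.

If $u\in C^a$ and $2N>a$, the left side of (16) is then $O(r_j^{2a})$. This forces $a\le m+1/2$.

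If $u\in C^2$, the left side is $o(r_j^4)$. For $1<m\le3/2$ we have $\gamma_j=1$ and $2m+1\le4$, so this contradicts (16). $\square$
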